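\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\B{\mathcal B}
\def\HH{\mathbb H}
\def\Z{\mathbb Z}
\def\pack{\mathscr P}
\def\Ap{\mathscr A}
\def\super{\widetilde\Gamma}
\DeclareMathOperator{\ball}{\mathsf{Ball}}
\DeclareMathOperator{\vol}{\mathsf{vol}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Apollonian packings in all dimensions]{Apollonian Ball Packings in All Dimensions and the Size of Their Residual Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hausdorff dimension of the residual set of an Apollonian or Boyd--Maxwell packing is usually estimated numerically, one packing at a time. We show that the Apollonian packing has an analogue in every dimension~$d$, and that the codimension of its residual set is asymptotic to $1/\sqrt2$ times the density of the lattice packing $A_d$. This follows from a general formula. For a Kleinian packing of congruence type, the codimension is an explicit multiple of the ratio between the boundary area and the volume of the convex core, up to a relative error exponentially small in~$d$. The same estimates give the asymptotic dimension of the disk packings attached to imaginary quadratic fields. We also prove that the tangency graph of the Apollonian packing is connected if and only if $d\le6$.
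\end{abstract}

\maketitle

\section{Introduction}

We relate two quantities attached to a ball packing with many symmetries: the Hausdorff dimension of its residual set, and the density of the hyperbolic mirrors that its balls define.

Boyd~\cite{Boy74} and Maxwell~\cite{Max82} generalized the Apollonian disk packing by means of Lorentzian Coxeter groups. Chen and Labb\'e~\cite{CL15} identified the residual sets of these packings with sets of limit roots, described their tangency graphs, and completed Maxwell's list. The list ends in dimension~$9$. Kapovich and Kontorovich~\cite{KK23} replaced Coxeter groups by geometrically finite groups, and showed that the resulting \emph{Kleinian packings} exist in every dimension.

A basic invariant of a packing is the Hausdorff dimension $\delta$ of its residual set. For the Apollonian packings of dimensions $2$ and $3$ it is approximately $1.3057$ and $2.4739$; see~\cite{Boy73,McM98,BPP94}. No closed formula is known for either number. Canary~\cite{Can92} and Burger and Canary~\cite{BC94} bounded the dimension of a limit set in terms of the convex core, but their upper and lower bounds do not match. In~\cite{KK23} it is shown that $\delta$ can be arbitrarily close to the ambient dimension.

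Our main result determines the codimension asymptotically. It involves the \emph{wall density}~$\rho$, a normalized ratio of the boundary area to the volume of the convex core. Definitions are given in Section~\ref{sec:Prelim}.

\begin{theorem}\label{thm:main}
For every Kleinian packing of dimension $d$ and of congruence type,
\[
d-\delta=\bigl(1+O(0.95^d)\bigr)\,\rho .
\]
The inequality $d-\delta\le(1+O(0.95^d))\rho$ holds for all Kleinian packings. The implied constants are absolute.
\end{theorem}

The wall density can be computed by counting lattice points. We do this for the configurations $\Ap_d$ that Baragar~\cite{Bar18} proposed as the Apollonian packings of higher dimension. They are defined by the lattice spanned by $d+2$ pairwise tangent balls. Using explicit fundamental domains, Baragar proved for $d\le8$ that $\Ap_d$ is a space-filling packing in which every ball belongs to a set of $d+2$ pairwise tangent balls~\cite{Bar18,Bar22}. Let $\beta_d$ denote the volume of the Euclidean unit ball of dimension~$d$.

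\begin{theorem}\label{thm:apollo}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] $\Ap_d$ is a Kleinian packing of congruence type, and its symmetry group is transitive on the balls. Every ball belongs to a set of $d+2$ pairwise tangent balls of $\Ap_d$.
\item[(ii)] The tangency graph of $\Ap_d$ is connected if $d\le6$, and has infinitely many components if $d\ge7$.
\item[(iii)] The residual set of $\Ap_d$ has Hausdorff dimension
\[
\delta_d=d-\frac{\beta_d}{\sqrt{2^{d+1}d}}\,\bigl(1+O(0.95^d)\bigr).
\]
\end{enumerate}
\end{theorem}

The lattice packing $A_d$ has density $\beta_d/\sqrt{2^d(d+1)}$, which gives the comparison in the abstract. In parts (i) and (ii) we claim novelty only for $d\ge9$, since Baragar describes the groups explicitly in lower dimensions.

We prove Theorem~\ref{thm:main} through Sullivan's relation between $\delta$ and the bottom of the Laplace spectrum, as in~\cite{Can92,BC94}. The key observation is that the boundary of the convex core has a collar of definite width, outside an exponentially small fraction of its area; see Lemma~\ref{lem:collar}. In high dimension this collar carries almost all the energy of the ground state, and a spectral gap forces the ground state to be nearly constant beyond it. The problem thus becomes one-dimensional. The same argument applies to disk packings of large discriminant; see Theorem~\ref{thm:schmidt}.

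Section~\ref{sec:Prelim} reviews Kleinian packings and the spectral results that we use. In Section~\ref{sec:Main} we compare the codimension with the wall density and prove Theorem~\ref{thm:main}. Section~\ref{sec:Apollo} treats the Apollonian packings and proves Theorem~\ref{thm:apollo}.

\section{Kleinian packings, convex cores and spectral gaps}\label{sec:Prelim}

\subsection{Balls and space-like vectors}

Let $d\ge2$, and let $(V,\B)$ be a Lorentz space of signature $(d+1,1)$. One sheet $\HH$ of the hyperboloid $\B(x,x)=-1$ is a model of hyperbolic $(d+1)$-space. Its boundary $S^d$ consists of the light-like rays in the closure of the cone over $\HH$. A \emph{unit vector} is a vector $b$ with $\B(b,b)=1$. It defines a hyperplane and a ball,
\[
H_b=\{x\in\HH\mid\B(x,b)=0\},\qquad \ball(b)=\{\xi\in S^d\mid\B(\xi,b)\ge0\}.
\]
The hyperbolic sine of the distance from $x\in\HH$ to $H_b$ is $|\B(x,b)|$. We write $\sigma_v$ for the reflection in a non-isotropic vector $v$.

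Let $b'\ne\pm b$ be another unit vector. The two hyperplanes are disjoint if and only if $|\B(b,b')|\ge1$, and their boundary spheres are disjoint if and only if $|\B(b,b')|>1$. If the two balls have disjoint interiors, then $\B(b,b')\le-1$, with equality exactly when they are tangent. See~\cite[Section~2]{Max82} for this correspondence.

\subsection{Kleinian packings}

In this paper a \emph{packing} of dimension $d$ is an infinite set $\pack$ of balls in $S^d$ with disjoint interiors and dense union. We identify the balls with their unit vectors. The \emph{residual set} is the complement of the interiors of the balls, and $\delta$ is its Hausdorff dimension. It contains spheres, so $\delta\ge d-1$. The \emph{chamber} of $\pack$ is
\[
C=\{x\in\HH\mid\B(x,b)\le0\text{ for all }b\in\pack\},
\]
and the hyperplanes $H_b$ with $b\in\pack$ are its \emph{walls}.

Following~\cite{KK23}, we call $\pack$ \emph{Kleinian} if its residual set is the limit set of a geometrically finite group $\Gamma$, called a \emph{symmetry group}. Geometric finiteness means that $\Gamma$ is discrete and virtually torsion-free, and that a metric neighborhood of its convex core has finite volume. The convex core of $X=\Gamma\backslash\HH$ is $M=\Gamma\backslash C$. Its volume $\vol(M)$ and the area $A$ of its boundary $\partial M=\Gamma\backslash\partial C$ are both finite.

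Let $|S^d|$ be the area of the unit sphere, and put
\begin{equation}\label{eqn:I}
I=\int_{-\infty}^{\infty}\frac{dt}{\cosh^dt}=\frac{|S^d|}{d\,\beta_d}.
\end{equation}
Since $\cosh t\le e^{t^2/2}$ and $d\ge2$, we have $\sqrt{2\pi/d}\le I\le2$.

\begin{definition}
The \emph{wall density} of a Kleinian packing is
\[
\rho=\frac{A}{d\,I\vol(M)}=\frac{\beta_d}{|S^d|}\cdot\frac{A}{\vol(M)}.
\]
\end{definition}

The wall density does not change when $\Gamma$ is replaced by a subgroup of finite index. By Santal\'o's formula, $1/\rho$ is the mean length of a geodesic segment of $M$ running from the boundary to the boundary.

\subsection{Packings from disjoint mirrors}

The reflections in the walls generate a group with strict fundamental domain $C$. Together with $\Gamma$ they generate the \emph{supergroup} $\super$. We have $\super\backslash\HH=M$, so $\super$ is a lattice. We need the following converse. It is a standard mechanism (compare~\cite{KN19,KK23}), and we include a proof for completeness.

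\begin{proposition}\label{prop:mirrors}
Let $\super$ be a lattice of isometries of $\HH$. Let $\mathcal H$ be a non-empty $\super$-invariant set of pairwise disjoint hyperplanes whose reflections lie in $\super$, and whose union has finite area modulo $\super$. Then the closure $C$ of any component of $\HH\setminus\bigcup\mathcal H$ is the chamber of a Kleinian packing. The stabilizer $\Gamma$ of $C$ in $\super$ is a symmetry group, with supergroup $\super$.
\end{proposition}

\begin{proof}
The reflections in $\mathcal H$ generate a discrete normal subgroup of $\super$ with strict fundamental domain $C$. So $\super$ is the semidirect product of this subgroup with $\Gamma$. It follows that $\Gamma\backslash C=\super\backslash\HH$ has finite volume, and $\Gamma\backslash\partial C=\super\backslash\bigcup\mathcal H$ has finite area.

The complement of $C$ is a union of disjoint half-spaces, which define balls with disjoint interiors. Every orbit of a lattice accumulates on all of $S^d$, so every open half-space meets $\bigcup\mathcal H$. Hence $C$ contains no half-space, and the balls have dense union. Consequently the residual set is the closure of the union of the boundary spheres.

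The stabilizer in $\Gamma$ of a wall acts on that wall as a lattice, so each boundary sphere lies in the limit set of $\Gamma$. Conversely, the limit set lies in the ideal boundary of $C$, which is the residual set. Finally, the $1$-neighborhood of $\Gamma\backslash C$ has finite volume, and $\Gamma$ is virtually torsion-free by Selberg's lemma applied to $\super$.
\end{proof}

\subsection{Spectral gaps}

Let $\lambda$ be the bottom of the spectrum of $X$. It is the infimum of $\int_X|\nabla u|^2/\int_Xu^2$ over non-zero smooth functions of compact support, or equivalently over the Sobolev space $H^1(X)$.

\begin{theorem}[Sullivan \cite{Sul84,Sul87}]\label{thm:sullivan}
If the limit set of a geometrically finite group has Hausdorff dimension $\delta\ge d/2$, then $\lambda=\delta(d-\delta)$.
\end{theorem}

This applies to every Kleinian packing, because $d-1\ge d/2$.

The \emph{spectral gap} $\mu$ of the lattice $\super$ is the largest constant such that
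\begin{equation}\label{eqn:poincare}
\mu\int_M(u-\bar u)^2\le\int_M|\nabla u|^2\qquad\text{for all }u\in H^1(M),
\end{equation}
where $\bar u$ is the mean of $u$ on $M$. No boundary condition is imposed, since a function on $C$ extends to $\HH$ by reflection.

We say that a Kleinian packing is \emph{of congruence type} if it has a supergroup containing, with finite index, a congruence subgroup of the special orthogonal group of an admissible quadratic form. Here a form over a totally real field is \emph{admissible} if it has signature $(d+1,1)$ at one real place and is definite at the others.

\begin{theorem}[Burger--Sarnak \cite{BS91}]\label{thm:gap}
The spectral gap of such a congruence subgroup is at least $(2d-1)/4$.
\end{theorem}

A lattice has at least the gap of any subgroup of finite index. So $\mu\ge3/4$ for packings of congruence type, and this is all that we use.

\section{Relation between residual dimension and wall density}\label{sec:Main}

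Throughout this section $\pack$ is a Kleinian packing, and we abbreviate
\[
\kappa=d\rho=\frac{A}{I\vol(M)}.
\]

\subsection{Collars of the walls}

For $b\in\pack$ and $y\in H_b$, the normal geodesic through $y$ is
\[
\gamma_y(t)=y\cosh t-b\sinh t .
\]
It enters $C$ at $t=0$. In the coordinates $(y,t)$ the volume element is $\cosh^dt\,dy\,dt$.

For another ball $b'\in\pack$, put $k=-\B(b,b')\ge1$ and $f(y)=-\B(y,b')>0$. Then
\[
-\B(\gamma_y(t),b')=f(y)\cosh t-k\sinh t .
\]
Given $r>0$, we call $y$ \emph{$r$-good} if
\begin{equation}\label{eqn:good}
f(y)>(k+1)\tanh r\qquad\text{for every }b'\in\pack\setminus\{b\}.
\end{equation}
If $y$ is $r$-good and $0\le t\le r$, then $-\B(\gamma_y(t),b')>\sinh t$ for every $b'\ne b$. So $\gamma_y(t)$ lies in $C$, and $H_b$ is its unique nearest wall. For $t<0$ the point $\gamma_y(t)$ lies behind $H_b$, and the half-spaces behind different walls are disjoint. Therefore the $\Gamma$-equivariant map $(y,t)\mapsto\gamma_y(t)$ is injective on the set of pairs with $y$ $r$-good and $t\le r$.

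Let $\theta(r)$ be the fraction of the area of $\partial M$ that is not $r$-good. We bound it using the disjoint shadows that underlie Basmajian's identity~\cite{Bas93}.

\begin{lemma}\label{lem:collar}
If $\tanh r<1/2$, then $\theta(r)\le(2\tanh r)^{d-1}$.
\end{lemma}

\begin{proof}
Put $c=2\tanh r<1$. The geodesic $\gamma_y$ ends at the ray of $y-b$, and $\B(y-b,b')=k-f(y)$. So the \emph{shadow} $\{y\in H_b\mid f(y)<k\}$ consists of the points whose normal geodesic ends in the interior of $\ball(b')$. The shadows of different balls on $H_b$ are therefore disjoint. Since $k+1\le2k$, a point that violates~\eqref{eqn:good} for $b'$ satisfies $f(y)\le ck$.

Let $v(s)$ be the area of $\{y\in H_b\mid f(y)\le s\}$ modulo the stabilizer in $\Gamma$ of the ordered pair $(b,b')$. Summing over the $\Gamma$-orbits of such pairs, we obtain
\[
\sum v(k)\le A,\qquad \theta(r)A\le\sum v(ck).
\]
It suffices to show that $v(ck)\le c^{d-1}v(k)$ for each pair.

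The projection of $b'$ to $b^\perp$ is $b'+kb$, and its square is $-a^2$, where $a=\sqrt{k^2-1}$. If $k>1$, then $f$ is $a$ times the hyperbolic cosine of the distance to a point of $H_b$. If $k=1$, then $f$ is the reciprocal of the height in a suitable upper half-space model of $H_b$, and the stabilizer acts by Euclidean isometries. In both cases $v$ vanishes on $[0,a]$, and
\[
v'(s)=\mathrm{const}\cdot(s^2-a^2)^{(d-2)/2}\qquad\text{for }s>a .
\]
Hence $v'(cs)\le c^{d-2}v'(s)$ for almost all $s$, and $v(ck)=\int_0^kc\,v'(cs)\,ds\le c^{d-1}v(k)$.
\end{proof}

\subsection{Two bounds for the bottom of the spectrum}

The first bound comes from a test function that is harmonic near the walls.

\begin{proposition}\label{prop:upper}
For every $R>0$,
\[
\frac\kappa\lambda\ge1-\frac1{\cosh^dR}-\kappa IR .
\]
\end{proposition}

\begin{proof}
Let $\tau\colon X\to\mathbb R$ be the signed distance to $\partial M$, positive in the interior of $M$. Every point $x$ has the form $\gamma_y(\tau(x))$ for some $y\in\partial M$. So for every measurable $g\ge0$,
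\begin{equation}\label{eqn:coarea}
\int_Xg\circ\tau\le A\int_{-\infty}^\infty g(t)\cosh^dt\,dt .
\end{equation}
Put $\varphi(t)=I^{-1}\int_{-\infty}^t\cosh^{-d}s\,ds$ and $u=\varphi\circ\tau$. By~\eqref{eqn:coarea} we have $\int_X|\nabla u|^2\le A/I$.

Since $\cosh(s+t)\ge\cosh s\cosh t$ for $s,t\ge0$,
\[
1-\varphi(t)=\varphi(-t)\le\tfrac12\cosh^{-d}t\qquad(t\ge0).
\]
With~\eqref{eqn:coarea}, this shows that $u$ is square-integrable outside $M$, so $u\in H^1(X)$. It also gives $1-u^2\le\cosh^{-d}\tau$ on $M$. Splitting $M$ at $\tau=R$, we get
\[
\int_M(1-u^2)\le AR+\vol(M)\cosh^{-d}R .
\]
Therefore $1/\lambda\ge(I/A)\bigl(\vol(M)(1-\cosh^{-d}R)-AR\bigr)$. Multiply by $\kappa$.
\end{proof}

The second bound uses the collar and the spectral gap.

\begin{proposition}\label{prop:lower}
Let $r>0$ satisfy $\theta=\theta(r)<1$, and put $J=\int_0^r\cosh^dt\,dt$. Then
\[
\kappa\le\frac1{(1-\theta)IJ}
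\qquad\text{and}\qquad
\frac\kappa\lambda\le\frac1{1-\theta}\Bigl(1+\frac1{\sqrt{\mu IJ}}\Bigr)^2+\frac\kappa\mu+\kappa .
\]
\end{proposition}

\begin{proof}
Let $G\subseteq\partial M$ be the set of $r$-good points, and let $N=\{\gamma_y(t)\mid y\in G,\ 0\le t\le r\}$. Then $N\subseteq M$ and $\vol(N)=(1-\theta)AJ$. This proves the first inequality.

Let $u$ be a smooth function of compact support on $X$, and put $E=\int_X|\nabla u|^2$. For $y\in G$, the function $u(\gamma_y(s))$ vanishes when $s$ is very negative. For $t\le r$, the Cauchy--Schwarz inequality gives
\[
u(\gamma_y(t))^2\le I\int_{-\infty}^r|\nabla u(\gamma_y(s))|^2\cosh^ds\,ds .
\]
By injectivity of the normal coordinates, the integral of the right side over $y\in G$ is at most $IE$. Multiplying by $\cosh^dt$ and integrating over $0\le t\le r$, we get $\int_Nu^2\le IJE$. The triangle inequality in $L^2(N)$ and~\eqref{eqn:poincare} now give
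\[
|\bar u|\sqrt{(1-\theta)AJ}\le\|u\|_{L^2(N)}+\|u-\bar u\|_{L^2(M)}\le\sqrt{IJE}+\sqrt{E/\mu}.
\]
Using~\eqref{eqn:poincare} once more,
\begin{equation}\label{eqn:inside}
\int_Mu^2\le\vol(M)\bar u^2+\frac E\mu\le\frac E{\kappa(1-\theta)}\Bigl(1+\frac1{\sqrt{\mu IJ}}\Bigr)^2+\frac E\mu .
\end{equation}

It remains to treat $X\setminus M$. For a smooth function $g$ of compact support on $[0,\infty)$, integration by parts gives
\[
0\le\int_0^\infty(g'+g\tanh t)^2\cosh^dt\,dt
=\int_0^\infty\Bigl(g'^2-\bigl(1+(d-2)\tanh^2t\bigr)g^2\Bigr)\cosh^dt\,dt .
\]
Applying this along the outward normal rays, we obtain $\int_{X\setminus M}u^2\le E$. We add this to~\eqref{eqn:inside}, multiply by $\kappa/E$, and take the supremum over $u$.
\end{proof}

\subsection{Packings of large dimension}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $r$ with $\tanh r=0.45$, so that $1/\cosh r<0.894$. By Lemma~\ref{lem:collar} we have $\theta\le0.9^{d-1}$. Moreover
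\[
J\ge\int_0^r\cosh^{d-1}t\,\sinh t\,dt=\frac{\cosh^dr-1}{d}.
\]
Together with $I\ge\sqrt{2\pi/d}$, this gives $1/(IJ)=O(0.9^d)$. So $\kappa=O(0.9^d)$ by Proposition~\ref{prop:lower}.

Suppose first that $d$ is large. Proposition~\ref{prop:upper} with $R=1$ gives $\lambda\le(1+O(0.9^d))\kappa$. For packings of congruence type we have $\mu\ge3/4$. Since $\sqrt{0.9}<0.95$, Proposition~\ref{prop:lower} then gives $\lambda\ge(1-O(0.95^d))\kappa$.

By Theorem~\ref{thm:sullivan} we have $d-\delta=\lambda/\delta\le\lambda=O(0.9^d)$. Hence $d-\delta=(1+O(0.9^d))\lambda/d$. Both assertions follow, as $\kappa=d\rho$.

For the finitely many remaining dimensions, the theorem only asserts that $d-\delta=O(\rho)$. If $\kappa\le1/4$, this follows from Proposition~\ref{prop:upper} with $R=1$. Otherwise it follows from $d-\delta\le1$.
\end{proof}

\subsection{Disk packings of large discriminant}

The two propositions are also asymptotically sharp in a fixed dimension, provided that the walls are far apart. We illustrate this for $d=2$, where $I=2$.

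Let $K$ be an imaginary quadratic field of discriminant $-D\le-7$, with ring of integers $\mathcal O$ and Dedekind zeta function $\zeta_K$. The orbit of the extended real line under $\mathrm{PSL}_2(\mathcal O)$ is the \emph{Schmidt arrangement} studied by Stange~\cite{Sta18}. Let $\mathcal H$ be the set of hyperbolic planes bounded by these circles. Let $\super$ be the lattice generated by $\mathrm{PSL}_2(\mathcal O)$ and complex conjugation.

\begin{theorem}\label{thm:schmidt}
The pair $(\super,\mathcal H)$ satisfies the hypotheses of Proposition~\ref{prop:mirrors}. As $D\to\infty$, the residual set of the resulting disk packing has dimension
\[
\delta_K=2-\frac{2\pi^3}{3\,\zeta_K(2)\,D^{3/2}}\bigl(1+O(D^{-1/2})\bigr).
\]
\end{theorem}

\begin{proof}
Represent the circle $\eta|z|^2+\im(\nu z)+\eta'=0$ by the vector $(\eta,\nu,\eta')$, with square $|\nu|^2-4\eta\eta'$. The real line is $(0,1,0)$; let $H_0$ be its plane. Its preimage under $\left(\begin{smallmatrix}g_1&g_2\\g_3&g_4\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathcal O)$ is the unit vector
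\[
\eta=\im(g_1\bar g_3),\qquad\nu=g_1\bar g_4-\bar g_2g_3,\qquad\eta'=\im(g_2\bar g_4).
\]
Imaginary parts of elements of $\mathcal O$ lie in $\frac{\sqrt D}2\Z$. So the product of the two vectors is
\[
\re\nu=1+2(\im g_1\im g_4-\im g_2\im g_3)\in1+\tfrac D2\Z .
\]
Its absolute value $k$ is either $1$ or at least $D/2-1$. In particular, the planes are pairwise disjoint.

A matrix of $\mathrm{SL}_2(\mathcal O)$ preserving the real line is either real or purely imaginary. The second case is impossible, since its determinant would lie in $\frac D4\Z$. Hence $\partial M=\mathrm{PSL}_2(\Z)\backslash H_0$ and $A=\pi/3$. The group $\mathrm{PSL}_2(\mathcal O)$ has covolume $D^{3/2}\zeta_K(2)/4\pi^2$ and spectral gap at least $3/4$; see~\cite{EGM98}. It has index two in $\super$, so
\[
\rho=\frac{A}{4\vol(M)}=\frac{2\pi^3}{3\,\zeta_K(2)\,D^{3/2}},\qquad\mu\ge\frac34 .
\]

Choose $r$ with $\cosh2r=D/3$, so that $J$ has the order of $D$. If $k\ge D/2-1$, then $k>\cosh2r$, and therefore $f\ge\sqrt{k^2-1}>(k+1)\tanh r$. So only tangent walls can violate~\eqref{eqn:good}.

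For a wall tangent to $H_0$, the polynomial $\eta x^2+(\im\nu)x+\eta'$ is non-zero and has discriminant zero. It therefore equals $\frac{\sqrt D}2j(qx-p)^2$, with $p,q$ coprime integers and $j$ a non-zero integer. Identifying $H_0$ with the upper half-plane, we get
\[
f(w)=\frac{\sqrt D}2\,|j|\,\frac{|qw-p|^2}{\im w}.
\]
A violation of~\eqref{eqn:good} requires $f(w)<2$. Then $w$ is equivalent under $\mathrm{PSL}_2(\Z)$ to a point with imaginary part greater than $\sqrt D/4$. These points have area at most $4/\sqrt D$ in $\partial M$, so $\theta(r)=O(D^{-1/2})$.

Since $\kappa=O(D^{-3/2})$, Proposition~\ref{prop:upper} with $R=\log D$ and Proposition~\ref{prop:lower} give $\lambda=(1+O(D^{-1/2}))\,2\rho$. We conclude by Theorem~\ref{thm:sullivan}.
\end{proof}

\section{Apollonian packings in all dimensions}\label{sec:Apollo}

\subsection{The Descartes lattice}

Put $n=d+2$. Let $\Lambda=\Z^n$ have standard basis $e_1,\dots,e_n$, and let $h(x)=\sum_ix_i$ be the \emph{height} of $x$. On $V=\mathbb R^n$ define
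\[
\B(x,y)=2\sum_ix_iy_i-h(x)h(y).
\]
The Gram matrix has eigenvalues $2,\dots,2,-d$. So $\B$ is Lorentzian, with determinant $-2^{d+1}d$. The $e_i$ are unit vectors with pairwise products $-1$. The vector $o=\sum_ie_i$ satisfies $\B(o,x)=-d\,h(x)$, so it is time-like. We take for $\HH$ the sheet on which $h>0$, and write $\bar o\in\HH$ for the normalization of $o$.

Let $\Sigma$ be the set of unit vectors of $\Lambda$. Since $\B(x,y)\equiv h(x)h(y)\pmod2$ on $\Lambda$, every $b\in\Sigma$ has odd height, and any two vectors of $\Sigma$ have odd product. So the hyperplanes $H_b$ with $b\in\Sigma$ are pairwise disjoint, and none contains $\bar o$. Let $C$ be the closure of the component of their complement that contains $\bar o$.

\begin{definition}[Baragar \cite{Bar18}]
The \emph{Apollonian packing} $\Ap_d$ is the set of $b\in\Sigma$ such that $h(b)>0$ and $H_b$ is a wall of $C$.
\end{definition}

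The distance from $\bar o$ to $H_b$ increases with $|h(b)|$. So no hyperplane of the arrangement separates $\bar o$ from $H_{e_i}$, and $\Ap_d$ contains the pairwise tangent balls $e_1,\dots,e_n$. After a stereographic projection the curvature of $\ball(b)$ is linear in $b$. Hence all curvatures are integers as soon as those of $e_1,\dots,e_n$ are.

Let $\super$ be the group of automorphisms of $(\Lambda,\B)$ that preserve $\HH$, and let $\Gamma$ be the stabilizer of $C$. The group $\super$ is an arithmetic lattice containing $\sigma_b$ for all $b\in\Sigma$. Since the hyperplanes are disjoint, each of them borders exactly one chamber on each side. Consequently,
\begin{equation}\label{eqn:stab}
\text{if $g\in\super$ maps one ball of $\Ap_d$ into $\Ap_d$, then $g\in\Gamma$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:apollo}\,(i)]
We show that $\super$ is transitive on $\Sigma$. For $b\in\Sigma$ we have $\Lambda=\Z b\oplus K_b$, where $K_b=\Lambda\cap b^\perp$. Vectors of $K_b$ have even height, so $\B/2$ makes $K_b$ an even lattice of signature $(d,1)$.

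The lattice $K_{e_1}$ has the basis $e_1+e_i$, $2\le i\le n$. Its Gram matrix has $0$ on the diagonal and $-1$ elsewhere. The discriminant group thus has generators $g_i$ and relations $g_i=\sum_jg_j$, so it is cyclic. An even indefinite lattice is unique in its genus if its rank exceeds the minimal number of generators of its discriminant group by at least two~\cite[Corollary~1.13.3]{Nik80}. This applies to $K_{e_1}$, which has rank $d+1\ge3$.

Now let $b\in\Sigma$, and let $p$ be a prime. The vectors $b\pm e_1$ have squares $2\pm2\B(b,e_1)$. These are multiples of $4$ with sum $4$. So one of the two vectors, say $v$, has square $4$ times a $p$-adic unit. As $h(v)$ is even, $\B(v,\Lambda)\subseteq2\Z$. Hence $\sigma_v$ preserves $\Lambda\otimes\Z_p$, and it sends $b$ to $\mp e_1$. So $K_b$ and $K_{e_1}$ lie in the same genus, and are therefore isomorphic.

We obtain an automorphism $g$ of $\Lambda$ with $g(e_1)=b$. One of $g$ and $-\sigma_bg$ preserves $\HH$, and both send $e_1$ to $b$. This proves transitivity.

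The stabilizer of $e_1$ acts on $H_{e_1}$ as an arithmetic lattice. So Proposition~\ref{prop:mirrors} applies, and $\Ap_d$ is a Kleinian packing with supergroup $\super$. In particular it is of congruence type. By~\eqref{eqn:stab}, the group $\Gamma$ is transitive on $\Ap_d$. Every ball therefore belongs to an image of $\{e_1,\dots,e_n\}$.
\end{proof}

\subsection{Coxeter system and tangency graph}

Consider the basis of $V$ given by
\[
\alpha_i=e_i-e_{i+1}\quad(1\le i<n),\qquad\alpha_n=e_n-e_1-e_2-e_3 .
\]
These vectors have square $4$ and even height, so their reflections lie in $\super$. Each of these reflections fixes some $e_j$. By~\eqref{eqn:stab}, they generate a subgroup $W$ of $\Gamma$.

The vectors $\alpha_i/2$ are the simple roots of a Lorentzian Coxeter system. Its graph is the cycle on the $d$ vertices $3,\dots,n$, with the path $1,2,3$ attached. For $d=2$ the cycle is an edge labeled $\infty$. Let $\omega_1,\dots,\omega_n$ be the fundamental weights, that is, the basis dual to the simple roots. Then $\omega_1=e_1$.

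Write $o=\sum_ic_i\alpha_i$. Then $c_n=-n/2$, and $c_1,\dots,c_{n-1}$ are the proper partial sums of
\[
\bigl(1-\tfrac n2,\ 1-\tfrac n2,\ 1-\tfrac n2,\ 1,\dots,1,\ 1+\tfrac n2\bigr).
\]
All $c_i$ are negative, so $h(\omega_i)=-2c_i/d>0$ for every $i$.

\begin{proposition}\label{prop:small}
If $d\le6$, then $\Ap_d=W(e_1)$, and its tangency graph is connected.
\end{proposition}

\begin{proof}
Deleting vertex $2$ from the Coxeter graph leaves $A_1+\widetilde A_{d-1}$, and deleting vertex $3$ leaves $A_2+A_{d-1}$. Deleting another vertex of the cycle leaves a tree with arms of lengths $2,p,q$, where $p+q=d-2\le4$. This tree is of finite type or is $\widetilde E_6$. So $\B$ is positive semidefinite on $\omega_i^\perp$ for $i\ge2$, and these weights are not space-like. As they have positive height, they lie in the closed convex cone over $\HH$.

Suppose that $b\in\Ap_d\setminus W(e_1)$, and choose such a $b$ of minimal height. After permuting coordinates, we have $\B(b,\alpha_i)\ge0$ for $i<n$. Since $h(\sigma_{\alpha_n}b)=h(b)+\B(b,\alpha_n)$, minimality gives $\B(b,\alpha_n)\ge0$ as well. Hence $b=ce_1+u$, where $c\ge0$ and $u$ is a non-negative combination of $\omega_2,\dots,\omega_n$. In particular $\B(u,u)\le0$. Also $\B(b,e_1)\le-1$, so $\B(u,e_1)=\B(b,e_1)-c<0$. Then
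\[
1=\B(b,b)=c\,\B(b,e_1)+c\,\B(u,e_1)+\B(u,u)\le0,
\]
a contradiction.

Each generator of $W$ maps the clique $\{e_1,\dots,e_n\}$ to a clique that meets it. By induction on the length in $W$, the union of the images of this clique is connected.
\end{proof}

The proof shows that for $d\le6$ the Coxeter system has level $2$ and $\Ap_d$ is its Boyd--Maxwell packing; compare~\cite{Max82,Bar22}. In higher dimensions we find spheres that avoid all the balls. They are analogues of the \emph{ghost circles} by which Stange disconnects Schmidt arrangements~\cite{Sta18}.

\begin{proposition}\label{prop:ghost}
If $d\ge7$, then some round $(d-1)$-sphere in $S^d$ is disjoint from every closed ball of $\Ap_d$. The tangency graph of $\Ap_d$ has infinitely many components.
\end{proposition}

\begin{proof}
Given odd integers $a_1,\dots,a_n$, let $v\in V$ be defined by $\B(v,e_i)=a_i$. Inverting the Gram matrix gives
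\[
\B(v,v)=\frac12\sum_ia_i^2-\frac1{2d}\Bigl(\sum_ia_i\Bigr)^2 .
\]
For $d\in\{7,8\}$ take $(a_i)=(3,3,1,\dots,1)$, so that $\B(v,v)=3-18/d$. For $d\ge9$ take $(a_i)=(3,1,\dots,1)$, so that $\B(v,v)=1-8/d$. In all cases $0<\B(v,v)<1$.

For $b\in\Sigma$, the integer $\B(v,b)=\sum_ia_ib_i$ has the parity of $h(b)$, which is odd. So the unit vector $\bar v$ in the direction of $v$ satisfies $|\B(\bar v,b)|>1$ for all $b\in\Sigma$. Hence $H_{\bar v}$ lies inside a chamber of the arrangement. After applying an element of $\super$, we may assume that this chamber is $C$. The boundary sphere $Z$ of $H_{\bar v}$ then lies in the residual set and meets the boundary of no ball. This proves the first assertion.

The balls have dense union, so each side of $Z$ contains balls, and $Z$ is determined by the resulting partition of $\Ap_d$. Tangent balls lie on the same side. The same holds for every image of $Z$ under $\Gamma$. If the tangency graph had finitely many components, then $Z$ would have finitely many images. Their union would be a non-empty closed invariant set, so it would contain the limit set of $\Gamma$. But the limit set contains the boundaries of the balls, which these spheres avoid.
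\end{proof}

Propositions~\ref{prop:small} and~\ref{prop:ghost} prove Theorem~\ref{thm:apollo}\,(ii).

\subsection{Computation of the wall density}

We count the vectors of $\Sigma$ in two ways, as in the dynamical approach to Siegel's mass formula. The first count is geometric.

\begin{theorem}[Duke--Rudnick--Sarnak \cite{DRS93}, Eskin--McMullen \cite{EM93}]\label{thm:count}
Let $\Gamma_0$ be a torsion-free lattice of isometries of $\HH$, of covolume $V_0$. Let $\mathcal H$ be a locally finite union of finitely many $\Gamma_0$-orbits of hyperplanes, of finite total area $A_0$ modulo $\Gamma_0$. As $R\to\infty$, the number of hyperplanes of $\mathcal H$ within distance $R$ of a given point is asymptotic to $(A_0/V_0)\int_{-R}^R\cosh^dt\,dt$.
\end{theorem}

The second count is given by the circle method. Put $q(x)=\B(x,x)$, and let
\[
s_p=\lim_{j\to\infty}p^{-j(n-1)}\,\#\{x\in\Lambda/p^j\Lambda\mid q(x)\equiv1\bmod p^j\}.
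\]

\begin{theorem}[Birch \cite{Bir62}]\label{thm:birch}
Let $n\ge5$, and let $\Omega\subset V$ be a convex body. As $T\to\infty$,
\[
\#(\Sigma\cap T\Omega)=\Bigl(s_\infty\prod_ps_p+o(1)\Bigr)T^{n-2},
\qquad s_\infty=\lim_{\varepsilon\to0}\frac{\vol\{x\in\Omega\mid|q(x)|<\varepsilon\}}{2\varepsilon}.
\]
Here the volume is normalized so that $\Lambda$ has covolume $1$.
\end{theorem}

Birch states the result for boxes, and it extends to convex bodies by approximation.

\begin{proposition}\label{prop:density}
For $d\ge3$, the wall density of $\Ap_d$ is
\[
\rho_d=\frac{\beta_d}{\sqrt{2^{d+1}d}}\Bigl(1+2^{-d/2}\cos\frac{\pi d}4\Bigr)\prod_{p\text{ odd}}s_p,
\qquad\text{and}\qquad|s_p-1|\le p^{-d/2}\text{ for odd }p.
\]
\end{proposition}

\begin{proof}
Let $N(T)$ be the number of $b\in\Sigma$ with $|\B(b,\bar o)|\le T=\sinh R$. It is twice the number of hyperplanes of the arrangement within distance $R$ of $\bar o$.

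Let $\Gamma_0$ be a torsion-free subgroup of finite index $m$ in $\super$. A generic point of $\HH$ has trivial stabilizer in $\super$, and a generic point of a mirror has a stabilizer of order two. So $V_0=m\vol(M)$ and $A_0=mA/2$. Theorem~\ref{thm:count} gives
\[
N(T)\sim\frac{2A}{\vol(M)}\cdot\frac{T^d}d .
\]

On the other hand, write $x=t\bar o+w$ with $w\perp\bar o$, so that $q(x)=|w|^2-t^2$. In these coordinates $\Lambda$ has covolume $\sqrt{2^{d+1}d}$. For $\Omega=\{|t|\le1,\ |w|\le2\}$ and large $T$, we have $N(T)=\#(\Sigma\cap T\Omega)$ and
\[
s_\infty=\frac1{\sqrt{2^{d+1}d}}\int_{-1}^1\frac{|S^d|}2\,|t|^{d-1}\,dt=\frac{|S^d|}{d\sqrt{2^{d+1}d}} .
\]
Comparing with Theorem~\ref{thm:birch}, we obtain
\[
\rho_d=\frac{\beta_d}{|S^d|}\cdot\frac A{\vol(M)}=\frac{\beta_d}{2\sqrt{2^{d+1}d}}\prod_ps_p .
\]

Let $p$ be odd. Every solution of $q(x)=1$ modulo $p$ is non-singular, so $s_p$ can be computed modulo $p$. The rank $\ell$ of $q$ modulo $p$ is at least $d+1$. For a non-degenerate form in $\ell$ variables over $\mathbb F_p$, the number of representations of $1$ differs from $p^{\ell-1}$ by at most $p^{(\ell-1)/2}$. Hence $|s_p-1|\le p^{-d/2}$.

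Let $p=2$. The image under $q$ of the Haar measure of $\Z_2^n$ is invariant under multiplication by squares of units, so it is uniform on $1+8\Z_2$. Thus $s_2$ is $8$ times the probability that $q(x)\equiv1\pmod8$. This congruence holds exactly when the number of odd coordinates of $x$ is $1$ modulo $4$. Therefore
\[
s_2=\frac8{2^n}\sum_{j\equiv1\ (4)}\binom nj
=\frac8{2^n}\Bigl(2^{n-2}+2^{n/2-1}\sin\frac{\pi n}4\Bigr)
=2\Bigl(1+2^{-d/2}\cos\frac{\pi d}4\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apollo}\,(iii)]
By Proposition~\ref{prop:density}, we have $\rho_d=(1+O(2^{-d/2}))\,\beta_d/\sqrt{2^{d+1}d}$. By part~(i), Theorem~\ref{thm:main} applies to $\Ap_d$.
\end{proof}

\subsection{Some remarks on the results}

\begin{remark}
The normalization in Proposition~\ref{prop:density} can be tested for $d=2$. There the Euler product is $1/G$, where $G$ is Catalan's constant, and the formula gives $\pi/4G\approx0.857$. The convex core of the classical Apollonian group is a regular ideal octahedron of volume $4G$, with four ideal triangles as boundary. This gives the same value. For $d=3$ one finds $\rho_3\approx0.491$. The codimensions in these two cases are about $0.694$ and $0.526$. Our theorem is asymptotic, and does not improve the numerical values known in low dimensions.
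\end{remark}

\begin{remark}
The description of residual sets by limit roots in~\cite{CL15} persists for every $\Ap_d$, if one allows root systems that may have infinite rank. Let $\Phi=\Gamma(\{\alpha_1,\dots,\alpha_n\})$. This set is infinite and discrete, and its vectors have constant square, so its limit directions are light-like. Suppose that distinct vectors $g_j(\alpha_i)$ converge in direction to $\xi$, and that $g_j(\bar o)$ converges to a point $\xi'$ of the limit set. Since $\B(g_j\alpha_i,g_j\bar o)$ is constant, $\xi$ and $\xi'$ are orthogonal, hence equal. This is the argument that Chen and Labb\'e use for limit weights. The limit directions of $\Phi$ thus form a non-empty closed invariant subset of the limit set. By minimality, they form the whole residual set.
\end{remark}

\begin{remark}
Two questions remain open. First, Theorem~\ref{thm:apollo}\,(ii) concerns only the Descartes lattice. We do not know whether some other Kleinian packing has a connected tangency graph in arbitrarily large dimension. Second, Lemma~\ref{lem:collar} uses the disjointness of the balls. We do not know whether Theorem~\ref{thm:main} extends to clusters of overlapping balls, such as those defined by the Weyl chambers of the unimodular Lorentzian lattices.
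\end{remark}

\end{document}
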